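\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\bu}{\mathbf u}
\newcommand{\bv}{\mathbf v}
\newcommand{\bx}{\mathbf x}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\mathrm d}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\title{Tracy--Widom law for the smallest singular value\\ of almost square random matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the smallest singular value of a $p\times n$ random matrix $X$ with independent centered entries of equal variance. Its limiting law is known to be universal when $k=n-p$ is fixed and when $k$ is comparable to $n$. We treat the whole range in between: if $k\to\infty$ and $k/n\to0$, the fluctuations follow the Tracy--Widom law. The entries need only have bounded moments of some order above four, and they need not be symmetric or identically distributed. When $k$ grows polynomially, we also prove edge universality for deformed matrices $Y+X$, where $Y$ may have full rank. The proof rests on an analysis of the rectangular free convolution as its left edge approaches the origin, and on an anisotropic local law that is uniform in $k$.
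\end{abstract}

\section{Introduction}

The smallest singular value of a matrix determines how much noise is amplified when a linear system is solved. It controls the accuracy of least squares regression, the conditioning of numerical algorithms and the performance of zero-forcing receivers in MIMO systems. In all of these, the delicate case is when there are only slightly more equations than unknowns. We consider a $p\times n$ matrix $X$ with independent centered entries of variance $n^{-1}$, where $p\le n$. We write $k=n-p$, and denote the smallest singular value by $\sigma(X)$.

Two regimes are well understood. If $p/n$ tends to a limit in $(0,1)$, then $\sigma(X)$ is close to $1-\sqrt{p/n}$ \cite{BY}. Feldheim and Sodin \cite{FS} proved that the fluctuations are Tracy--Widom for symmetric subgaussian entries, and the assumptions were relaxed in \cite{PY,BLX}. If $k$ is fixed, then $n\sigma(X)$ has a hard edge limit. It was computed for Gaussian matrices by Edelman \cite{Ed}, and shown to be universal by Tao and Vu \cite{TV} under a high moment assumption; see also \cite{CL}. Their method also tolerates a slowly growing $k$.

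Much less is known in the almost square regime $1\ll k\ll n$. For subgaussian entries, Rudelson and Vershynin \cite{RV} showed that $\sigma(X)$ is at least of order $k/n$. For Gaussian and related ensembles, the passage from the hard edge to the soft edge was studied in \cite{BF,RR,DMT}. To the best of our knowledge, universality of the limiting law across this regime has remained open, even for random signs. One obstacle is that the local laws near the origin require the matrix to be either square or properly rectangular \cite{CMS,AEK}. In this paper we prove the Tracy--Widom law for every sequence with $k\to\infty$ and $k/n\to0$.

Our starting point is the work of Ding and Yang \cite{DY} on the right edge of $Y+\sqrt tX$ for $t\ll1$. There, the classical estimates on the rectangular free convolution blow up as $t\to0$. The remedy is to analyze the subordination function on its own small scale, to base an anisotropic local law on that analysis, and then to compare with Gaussian noise. We carry this idea to the left edge, where the small parameter is $k/n$ and the edge runs into the origin. After rescaling by $k/n$, the equation for the subordination function becomes a nondegenerate quadratic. As a result, the resolvent near the edge is close to a constant real matrix. This fact is enough for the comparison, so we need neither eigenvalue rigidity nor Dyson Brownian motion.

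Several tools are borrowed. Our estimate on the self-consistent equation is a crude version of the one in \cite{HKR}, and the induction on scales follows \cite{KY}. The comparison scheme goes back to \cite{TV,EYY}. That terms of odd order are smaller than they appear is familiar from \cite{KY,SX}; we obtain this gain by changing the sign of a row. For very small $k$ we use the sampling argument of \cite{TV}. The Gaussian case is treated by the method of \cite{RRV}. We understand that this case is also covered by recent work of Li, Valk\'o and Xu \cite{LVX} on $\beta$-ensembles. We claim no novelty for it, and include a proof for completeness.

Section \ref{s:main} states the results. Section \ref{s:free} analyzes the rectangular free convolution, and Section \ref{s:local} proves the local law. Sections \ref{s:large} and \ref{s:small} compare $X$ with a Gaussian matrix for large and small $k$, respectively. Section \ref{s:gauss} identifies the limit.

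\medskip\noindent{\bf Convention.} Throughout, $n$ is large. The positive constants $c,C$ may change from line to line, and may depend on $\tau$ below and on other fixed exponents. An event holds \emph{with high probability} if its probability is at least $1-n^{-C}$ for every fixed $C$. We write $\xi\prec\xi'$ if, for every $\eps>0$, we have $|\xi|\le n^\eps\xi'$ with high probability, uniformly in all parameters.

\section{Main results}\label{s:main}

\subsection{The model and rectangular free convolution}

Fix $\tau\in(0,1/5]$ and put $\delta=k/n$. The entries of $X$ are real and independent, with
\begin{equation}\label{moments}
\E x_{i\mu}=0,\qquad \E x_{i\mu}^2=n^{-1},\qquad \E|\sqrt n\,x_{i\mu}|^{4+\tau}\le\tau^{-1}.
\end{equation}
We write $X^G$ for the Gaussian case. Let $Y$ be a deterministic real $p\times n$ matrix, and let $d_1,\dots,d_p$ be the eigenvalues of $YY^\top$. We assume that
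\begin{equation}\label{signal}
\|Y\|\le\tau^{-1},\qquad \frac1n\sum_{i=1}^p\frac1{d_i+\tau}\ge1 .
\end{equation}
The second condition says that the noise is strong enough to bring the spectrum close to the origin. The choice $Y=0$ is allowed whenever $\delta\le1/2$. Define
\[
m_0(\zeta)=\frac1n\sum_{i=1}^p\frac1{d_i-\zeta},\qquad b(\zeta)=1-m_0(\zeta),\qquad \Phi(\zeta)=\zeta\, b(\zeta)^2+\delta\, b(\zeta).
\]
The function $\Phi$ inverts the subordination function of the rectangular free convolution, and its local extrema give the spectral edges \cite{VLM,DY}. The function $b$ decreases on $(-\infty,0)$ and has one zero $-w_0^2$ there, with $\sqrt\tau\le w_0\le1$. We define the left edge $E_-\ge0$ by
\begin{equation}\label{edge}
E_-^2=\max_{\zeta\le-w_0^2}\Phi(\zeta).
\end{equation}
For $Y=0$ we have $\Phi(\zeta)=(\zeta+1)(\zeta+p/n)/\zeta$, and hence $E_-=1-\sqrt{p/n}$.

\subsection{Edge universality}

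Let $F_1$ be the Tracy--Widom distribution function of the Gaussian orthogonal ensemble.

\begin{theorem}\label{t:TW}
Suppose that \eqref{moments} holds, $k\to\infty$ and $k/n\to0$. Then for every $x\in\mathbb R$,
\begin{equation}\label{TW}
\P\left((2k^2)^{1/3}\Big(1-\frac{\sigma(X)}{1-\sqrt{p/n}}\Big)\le x\right)\longrightarrow F_1(x).
\end{equation}
\end{theorem}

The fluctuations of $\sigma(X)$ are thus of order $k^{1/3}/n$. We prove the theorem by establishing, on a finer scale $\ell$, the comparison
\begin{equation}\label{compare}
\P\big(\sigma(Y+X^G)\le E-\ell\big)-n^{-c}\le\P\big(\sigma(Y+X)\le E\big)\le\P\big(\sigma(Y+X^G)\le E+\ell\big)+n^{-c}.
\end{equation}

\begin{theorem}\label{t:large}
There is $\delta_0=\delta_0(\tau)>0$ with the following property. Fix $\vartheta>0$, and suppose that \eqref{moments} and \eqref{signal} hold and $n^\vartheta\le k\le\delta_0n$. If $Y\ne0$, suppose also that $\E x_{i\mu}^3=0$ for all $i,\mu$. Then \eqref{compare} holds with $\ell=2k^{1/4}/n$ for all $E$ such that $|E-E_-|\le k^{1/2}/n$.
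\end{theorem}

\begin{theorem}\label{t:small}
Suppose that \eqref{moments} holds, $Y=0$ and $0\le k\le n^{1/1000}$. Then \eqref{compare} holds with $\ell=n^{-1-c}$ for all $E$.
\end{theorem}

In particular, the universality theorem of Tao and Vu for fixed $k$ holds with $4+\tau$ moments. Theorem \ref{t:large} also identifies the limit in the presence of a signal of growing rank.

\begin{corollary}\label{c:rank}
In the setting of Theorem \ref{t:large}, suppose that $k/n\to0$ and $\operatorname{rank}Y=o(nk^{-2/3})$. Then \eqref{TW} holds with $\sigma(Y+X)$ in place of $\sigma(X)$.
\end{corollary}

\begin{remark}
For signals of larger rank, Theorem \ref{t:large} shows that the distribution function of $\sigma(Y+X)$ near $E_-$ depends asymptotically only on the singular values of $Y$. We do not prove that $\sigma(Y+X)$ lies near $E_-$ in that generality, nor do we identify its law. We also do not claim that the exponent $4+\tau$ is optimal.
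\end{remark}

\subsection{Statistical applications}

Theorem \ref{t:TW} gives $\sigma(X)=(1+o(1))k/(2n)$ in probability as soon as $1\ll k\ll n$. The worst-case noise amplification $\sigma(X)^{-2}$ of a nearly saturated least squares problem is therefore close to $4n^2/k^2$, and its quantiles can be read from $F_1$. Next, suppose that we observe $\sqrt t\,(Y+X)$ with an unknown noise level $t$. Under the assumptions of Corollary \ref{c:rank}, the smallest singular value gives a confidence interval for $t$ of relative length $O(k^{-2/3})$. The interval requires no knowledge of the interference $Y$ or of the noise distribution.

\section{Analysis of rectangular free convolution}\label{s:free}

This section is deterministic. We assume \eqref{signal} and $\delta\le\delta_0$, where $\delta_0$ is chosen after all other constants of the section.

\subsection{The left edge}

Here $\delta>0$. The function $b$ is analytic and bounded in the disc of radius $\tau/2$ around $-w_0^2$, and $b'(-w_0^2)\le-c$. Hence $b$ is injective on a disc of radius $c$ around $-w_0^2$. Its inverse $\psi$ has bounded derivatives on a disc of radius $c$ around $0$. Put
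\[
\phi(x)=x+x^2\psi(\delta x),\qquad\text{so that}\qquad\Phi(\psi(\delta x))=\delta^2\phi(x).
\]
On any fixed disc, $\phi(x)=x-w_0^2x^2+O(\delta)$, and the same holds for the first two derivatives.

For $\zeta\le-w_0^2$ we have $b\ge0$ and $\Phi\le\delta b-w_0^2b^2$, so $\Phi>0$ forces $b<\delta/w_0^2$. The maximum in \eqref{edge} is therefore attained at $\psi(\delta x_*)$, where $x_*=(2w_0^2)^{-1}+O(\delta)$ is the real critical point of $\phi$. It follows that
\begin{equation}\label{edge2}
E_-^2=\delta^2\phi(x_*),\qquad E_-=\frac{\delta}{2w_0}+O(\delta^2)\in\Big[\frac\delta3,\frac{\delta}{\sqrt\tau}\Big].
\end{equation}
Taylor's formula gives, for complex $x$ in any fixed disc,
\begin{equation}\label{quad}
|\phi(x)-\phi(x_*)|\ge c|x-x_*|^2 .
\end{equation}

For $\omega=(\omega_1,\omega_2)$ with $\zeta=\omega_1\omega_2\notin[0,\infty)$, define
\begin{equation}\label{R}
R(\omega)=\begin{pmatrix}-\omega_1I_p&Y\\Y^\top&-\omega_2I_n\end{pmatrix}^{-1}
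=\begin{pmatrix}\omega_2(YY^\top-\zeta)^{-1}&Y(Y^\top Y-\zeta)^{-1}\\(Y^\top Y-\zeta)^{-1}Y^\top&\omega_1(Y^\top Y-\zeta)^{-1}\end{pmatrix}.
\end{equation}
Let $\omega_2^*=E_-/(\delta x_*)$ and $\omega_1^*=\omega_2^*-\delta/E_-$. By \eqref{edge2}, $\omega_1^*\omega_2^*=\psi(\delta x_*)\le-w_0^2$. Thus $R_*:=R(\omega^*)$ is a \emph{real} matrix with $\|R_*\|\le C$.

\subsection{Stability of the subordination function}

For $\re w>0$ put
\[
h(w)=w\,b(-w^2)=w-\frac1{2n}\sum_{i=1}^p\Big(\frac1{w+\ii\sqrt{d_i}}+\frac1{w-\ii\sqrt{d_i}}\Big).
\]
We have $h(w_0)=0$, and $h'(w)=b(-w^2)+2w^2m_0'(-w^2)\ge c$ for real $w\ge w_0$. So for each $\eta\ge0$ there is a unique $w_\eta\ge w_0$ with $h(w_\eta)=\eta$. It is Lipschitz in $\eta$, and $w_\eta=\eta+O(1/\eta)$. Since $|h''|\le C$ for $\re w\ge w_0/2$, there is $c_1=c_1(\tau)<w_0/2$ such that
\begin{equation}\label{hinv}
|h(w)-\eta|\ge c|w-w_\eta|\qquad\text{whenever }|w-w_\eta|\le c_1 .
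\end{equation}
Choose a constant $T$ that is large compared with $1/c_1$, and for $\eps>0$ define
\[
\mathcal D_\eps=\big\{z=E+\ii\eta:\ 0\le E\le2\delta/\sqrt\tau,\ \ n^{-1+\eps}\le\eta\le T,\ \ |z|\ge\delta/4\big\}.
\]

\begin{lemma}\label{l:stab}
Let $z\in\mathcal D_\eps$, and let $\omega_1,\omega_2$ lie in the upper half-plane with $\omega_2-\omega_1=\delta/z$. Put $\zeta=\omega_1\omega_2$ and $w=\sqrt{-\zeta}$, and suppose that $|w-w_\eta|\le c_1$.
\begin{enumerate}
\item[(i)] We have $c\le|\omega_1|,|\omega_2|\le C$, $\operatorname{dist}(\zeta,[0,\infty))\ge c$ and $\|R(\omega)\|\le C$.
\item[(ii)] If $|\omega_2b(\zeta)-z|\le\mathcal E\le\delta_0$, then $|w-w_\eta|\le C(\delta+\mathcal E)\le c_1/2$.
\item[(iii)] If in addition $\delta>0$ and $|z-E_-|\le\kappa\delta$ with $\kappa\le1$, then $\|R(\omega)-R_*\|\le C\sqrt{\mathcal E+\kappa}$.
\end{enumerate}
\end{lemma}

\begin{proof}
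(i) For $d\ge0$ we have $|d-\zeta|=|w+\ii\sqrt d|\,|w-\ii\sqrt d|\ge w_0^2/4$. Also $|\omega_1\omega_2|\le C$ and $|\omega_2-\omega_1|\le4$. The claims follow from these bounds and \eqref{R}.

(ii) Write $b=b(\zeta)$ and $\mathcal E'=\delta+\mathcal E$. Since $b=z/\omega_2+O(\mathcal E)$, we have $(\delta/z)b=O(\mathcal E')$. Therefore
\[
\omega_2b=\ii\eta+O(\mathcal E'),\qquad\omega_1b=\ii\eta+O(\mathcal E').
\]
Let $L$ be a large constant. If $\eta\le L\mathcal E'$, then $b=O(\mathcal E')$, and so $h(w)=wb=\eta+O(\mathcal E')$. If $\eta>L\mathcal E'$, then $\omega_1/\omega_2=1+O(\mathcal E'/\eta)$, and so $\ii w=\pm\omega_2(1+O(\mathcal E'/\eta))$. The sign is $+$, because $\im(\ii w)\ge w_0/2$, $\im\omega_2>0$ and $L$ is large. Again $h(w)=\eta+O(\mathcal E')$. Now apply \eqref{hinv}.

(iii) Here $\eta\le\delta$, so (ii) gives $|\zeta+w_0^2|\le C\mathcal E'$, and thus $\zeta=\psi(b)$. Put $x=z/(\delta\omega_2)$. Then $c\le|x|\le C$ and $b=\delta x+O(\mathcal E)$, so that $\zeta=\psi(\delta x)+O(\mathcal E)$. Multiplying $\omega_2^2=(\delta/z)\omega_2+\zeta$ by $x^2$ gives
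\[
z^2/\delta^2=x+\zeta x^2=\phi(x)+O(\mathcal E).
\]
By \eqref{edge2} and \eqref{quad}, $|x-x_*|\le C\sqrt{\mathcal E+\kappa}$. The same bound follows for $|\omega-\omega^*|$, and the resolvent identity finishes the proof.
\end{proof}

\section{The local law}\label{s:local}

\subsection{Basic tools}

Put $\gamma=\tau/20$. Let $\mathcal C$ be the class of matrices whose entries are independent, have densities, and satisfy
\[
\E x_{i\mu}=0,\qquad\E x_{i\mu}^2=n^{-1},\qquad\E x_{i\mu}^4\le C_0n^{-2},\qquad|x_{i\mu}|\le n^{-\gamma},
\]
where $C_0=C_0(\tau)$ is large. We stay in this class if we change signs of entries, delete rows, or mix the entries of two independent members.

\begin{lemma}\label{l:trunc}
Every $X$ satisfying \eqref{moments} can be coupled with some $\widehat X\in\mathcal C$ so that $\|X-\widehat X\|\le n^{-8}$ with probability $1-O(n^{-\tau/4})$, and $\E\widehat x_{i\mu}^3=\E x_{i\mu}^3+O(n^{-2-\tau/4})$.
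\end{lemma}

\begin{proof}
Let $\xi=\sqrt n\,x_{i\mu}$ and $L=n^{1/2-\gamma}/3$. Let $B$ be the union of $\{|\xi|>L\}$ and an independent event of probability $2\tau^{-1}L^{-4-\tau}$. Then $\P(B)=O(L^{-4-\tau})=O(n^{-2-\tau/4})$ and $\E[\xi^2\mid B]\le L^2$. On $B$, replace $\xi$ by its conditional mean plus or minus its conditional standard deviation, with an independent fair sign.

The new variable $\xi'$ is bounded by $\sqrt2L$, has the same first two moments as $\xi$, and has a bounded fourth moment. The third moment changes by $O(L^{-1-\tau})=O(n^{-1/2-\tau/4})$. Finally, let $\sqrt n\,\widehat x_{i\mu}=(1-n^{-20})^{1/2}\xi'+n^{-10}U$, where $U$ is independent, uniform, centered and of variance one.
\end{proof}

From now on $X\in\mathcal C$. Let $\mathcal I_1=\{1,\dots,p\}$ and $\mathcal I_2=\{p+1,\dots,p+n\}$; we index the columns of $X$ by $\mathcal I_2$. Define
\[
A=\begin{pmatrix}0&Y\\Y^\top&0\end{pmatrix},\qquad W=\begin{pmatrix}0&X\\X^\top&0\end{pmatrix},\qquad H=A+W,\qquad G(z)=(H-z)^{-1}.
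\]
We write $G_{\bu\bv}=\bu^\top G\bv$, and similarly $G_{i\bv}$. Put
\[
g_\alpha=\frac1n\sum_{i\in\mathcal I_\alpha}G_{ii},\qquad\omega_1=z+g_2,\qquad\omega_2=z+g_1,\qquad\zeta=\omega_1\omega_2,\qquad w=\sqrt{-\zeta}.
\]
The singular value decomposition shows that $\omega_2-\omega_1=\delta/z$ exactly. With $S=\operatorname{diag}(g_2I_p,g_1I_n)$ we have
\begin{equation}\label{D}
D:=(W+S)G=I-(A-z-S)G,\qquad G=R(\omega)-R(\omega)D .
\end{equation}
We use two standard facts.
\begin{enumerate}
\item[(W)] For real $\bv$ we have $\|G\bv\|^2=\eta^{-1}\im G_{\bv\bv}$.
\item[(P)] Suppose that $|G_{\bu\bv}|\le M_0\le n^{\gamma/2}$ for all $\bu,\bv$ in a family that contains the coordinate vectors. Replace one entry of $X$ by any number in $[-n^{-\gamma},n^{-\gamma}]$. Then these $G_{\bu\bv}$ change by $O(M_0^2n^{-\gamma})$, by the Woodbury formula for a perturbation of rank two.
\end{enumerate}

\begin{proposition}\label{p:local}
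Fix $\eps>0$, and suppose that $X\in\mathcal C$, \eqref{signal} holds and $0\le\delta\le\delta_0$. Let $\bu,\bv$ be deterministic real unit vectors. With high probability, for all $z\in\mathcal D_\eps$,
\[
|w-w_\eta|\le c_1,\qquad|\omega_2b(\zeta)-z|\le n^{-c},\qquad|G_{\bu\bv}-R(\omega)_{\bu\bv}|\le n^{-c}.
\]
\end{proposition}

\subsection{The self-consistent equation}

Put $\theta=\min(\eps/2,\gamma)$ and $M=n^{\theta/100}$.

\begin{lemma}\label{l:D}
Let $z\in\mathcal D_\eps$. Suppose that $G_{\bu\bv}\prec M$ for all deterministic unit vectors $\bu,\bv$. Then $D_{\bu\bv}\prec n^{-\theta/4}$ for all such vectors.
\end{lemma}

\begin{proof}
We may take $\bu,\bv$ real. Let $\bu^1,\bu^2$ be the parts of $\bu$ supported on $\mathcal I_1,\mathcal I_2$. By \eqref{D},
\begin{equation}\label{Duv}
\mathsf D:=D_{\bu\bv}=\bu^\top\bv-G_{A\bu,\bv}+\omega_1G_{\bu^1\bv}+\omega_2G_{\bu^2\bv}.
\end{equation}
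Fix an integer $q\ge1$, and put $Q=\mathsf D^{q-1}\overline{\mathsf D}{}^q$ and $\Lambda=M^3n^{-\theta/3}\le n^{-\theta/4}$. Sums over $(i,j)$ run over ordered pairs of indices in different blocks, and $\partial_{ij}$ is the derivative in the entry $W_{ij}=W_{ji}$. We have
\[
\E|\mathsf D|^{2q}=\sum_{(i,j)}u_i\,\E\big[W_{ij}G_{j\bv}Q\big]+\E\big[(SG)_{\bu\bv}Q\big].
\]
To each $W_{ij}$ we apply the cumulant expansion
\[
\E\,\xi f(\xi)=\sum_{r=1}^L\frac{\kappa_{r+1}(\xi)}{r!}\E f^{(r)}(\xi)+O_L\Big(n^{-\gamma(L+2)}\sup_{|y|\le n^{-\gamma}}|f^{(L+1)}(y)|\Big),
\]
which holds for centered $\xi$ with $|\xi|\le n^{-\gamma}$. All the quantities below are bounded deterministically by a power of $n$, so we may take expectations of $\prec$ bounds. By (P), the remainders sum to $\prec n^{2-\gamma(L+2)}M^{L+4q}$. This is less than $\Lambda^{2q}$ for large $L$.

\emph{The term $r=1$.} It is the expectation of
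\[
-\frac1n\sum_{(i,j)}u_i\big(G_{jj}G_{i\bv}+G_{ji}G_{j\bv}\big)Q+\frac1n\sum_{(i,j)}u_iG_{j\bv}\,\partial_{ij}Q .
\]
The part containing $G_{jj}$ cancels $(SG)_{\bu\bv}Q$. For the other parts we use
\[
\partial_{ij}G_{\bx\bv}=-G_{\bx i}G_{j\bv}-G_{\bx j}G_{i\bv},\qquad\partial_{ij}g_\alpha=-\frac2n\sum_{l\in\mathcal I_\alpha}G_{li}G_{lj}.
\]
We sum over $i$ before taking absolute values, which replaces the index $i$ by $\bu^1$ or $\bu^2$. By (W), a sum over one index of a product of two resolvent entries is $\prec M/\eta$. Hence, for bounded deterministic $\bx$,
\[
\frac1n\sum_{(i,j)}u_iG_{ji}G_{j\bv},\qquad\frac1n\sum_{(i,j)}u_iG_{j\bv}\,\partial_{ij}G_{\bx\bv},\qquad\frac1n\sum_{(i,j)}u_iG_{j\bv}\,\partial_{ij}g_\alpha
\]
are all $\prec M^2/(n\eta)$. The same holds when the differentiated factor is conjugated. By \eqref{Duv} and $(n\eta)^{-1}\le n^{-2\theta}$, what remains of the term $r=1$ is $\prec\Lambda^2(\E|\mathsf D|^{2q-1}+\E|\mathsf D|^{2q-2})$.

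\emph{The terms $r\ge2$.} In the class $\mathcal C$ we have $|\kappa_{r+1}|\le C_rn^{-3/2-\gamma(r-2)}$. The derivative $\partial_{ij}^sG_{j\bv}$ is a sum of products of $s+1$ resolvent entries, one of which is $G_{i\bv}$ or $G_{j\bv}$. Also $\partial_{ij}^s\mathsf D\prec M^{s+2}$ by \eqref{Duv}. By Cauchy--Schwarz and (W),
\[
n^{-3/2}\sum_{(i,j)}|u_i|\big(|G_{i\bv}|+|G_{j\bv}|\big)\le Cn^{-1/2}\|G\bv\|\prec Mn^{-\theta}.
\]
So a term in which $l\le r$ of the factors of $Q$ are differentiated is
\[
\prec M^{3r+1}n^{-\theta(r-1)}\,\E|\mathsf D|^{2q-1-l}\le\Lambda^{l+1}\,\E|\mathsf D|^{2q-1-l},
\]
where we used $r-1\ge(r+1)/3$.

Altogether, $\E|\mathsf D|^{2q}\prec\sum_{l=1}^{2q}\Lambda^l\,\E|\mathsf D|^{2q-l}$. Young's inequality gives $\E|\mathsf D|^{2q}\prec\Lambda^{2q}$, and Markov's inequality concludes the proof.
\end{proof}

\subsection{Proof of Proposition \ref{p:local}}

Suppose that $G_{\bu\bv}\prec1$ for all deterministic unit vectors and all $z\in\mathcal D_\eps$ with $\im z\ge\eta_1$. This is trivial for $\eta_1=T$. We prove the proposition for $\im z\ge\eta_1/M$. By Lemma \ref{l:stab}(i), this renews the hypothesis at $\eta_1/M$, so a bounded number of steps covers $\mathcal D_\eps$.

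For $z\in\mathcal D_\eps$, the vertical segment from $z$ to height $T$ lies in $\mathcal D_\eps$. The function $\eta\im G_{\bu\bu}$ is nondecreasing in $\eta$. Hence (W) gives $|\partial_\eta G_{\bu\bv}|\le\|G\bu\|\|G\bv\|\prec\eta_1/\eta^2$ for $\eta\le\eta_1$. Integrating, we get $G_{\bu\bv}\prec M$ for $\eta\ge\eta_1/M$, so Lemma \ref{l:D} applies.

Consider deterministic pairs $\omega'$ that obey the bounds of Lemma \ref{l:stab}(i). For these, $(R(\omega')D)_{\bu\bv}\prec n^{-\theta/4}$. This quantity is Lipschitz in $(z,\omega')$, with a constant that is polynomial in $n$. Take a union bound over a net. With high probability, $|(R(\omega')D)_{\bu\bv}|\le n^{-\theta/5}$ for all these $(z,\omega')$ at once, both for the given vectors and for all coordinate vectors.

On this event, suppose that $|w-w_\eta|\le c_1$ at some $z$. We may then take $\omega'=\omega$, and \eqref{D} gives $|G_{\bu\bv}-R(\omega)_{\bu\bv}|\le n^{-\theta/5}$. Summing the diagonal entries over $\mathcal I_1$ gives $g_1=\omega_2m_0(\zeta)+O(n^{-\theta/5})$, which is the same as
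\[
\omega_2b(\zeta)=z+O(n^{-\theta/5}).
\]
By Lemma \ref{l:stab}(ii), in fact $|w-w_\eta|\le c_1/2$.

At $\eta=T$ we have $|g_\alpha|\le1/T$, so $|w-w_T|=O(1/T+\delta)\le c_1$. Moreover, $w$ is continuous in $\eta$, since $\omega_1\omega_2\notin[0,\infty)$. Hence $|w-w_\eta|\le c_1$ along every vertical segment, and all three bounds follow. \qed

\section{Proof of Theorem \ref{t:large}}\label{s:large}

Let $\ell_1=k^{1/4}/n$ and $|E-E_-|\le2k^{1/2}/n$. Choose a smooth even function $f$ with values in $[0,1]$, equal to $1$ on $[-E,E]$ and to $0$ outside $[-E-\ell_1,E+\ell_1]$, such that $|f^{(j)}|\le C_j\ell_1^{-j}$. Choose a smooth function $F$ with values in $[0,1]$, equal to $1$ on $(-\infty,1/3]$ and to $0$ on $[2/3,\infty)$. Let $\sigma_1,\dots,\sigma_p$ be the singular values of $Y+X$, and put
\[
\mathcal N=\sum_{i=1}^pf(\sigma_i)=\frac12\big(\operatorname{Tr}f(H)-k\big),\qquad\Theta(X)=F(\mathcal N).
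\]
Then
\[
\mathbf 1\{\sigma(Y+X)>E+\ell_1\}\le\Theta(X)\le\mathbf 1\{\sigma(Y+X)>E\}.
\]
Let $X^0,X^1\in\mathcal C$ be the truncations of $X^G$ and $X$ from Lemma \ref{l:trunc}, taken independent. It suffices to show that
\begin{equation}\label{goal}
|\E\Theta(X^0)-\E\Theta(X^1)|\le n^{-c}.
\end{equation}

\begin{lemma}\label{l:der}
Let $X\in\mathcal C$, and let $\partial^r$ be any partial derivative of order $1\le r\le6$ in the matrix entries. Then $\E\sup_{X'}|\partial^r\Theta(X')|\le n^{-c}$. The supremum is over all $X'$ obtained by replacing at most two entries of $X$ with numbers in $[-n^{-\gamma},n^{-\gamma}]$.
\end{lemma}

\begin{proof}
By the chain rule, it suffices to show that $|\partial^r\mathcal N|\le n^C$ always, and that $|\partial^r\mathcal N|\le n^{-c}$ for all $X'$ with high probability. Let $g=f'\mathbf 1_{(0,\infty)}$, so that $f'(x)=g(x)-g(-x)$. Conjugation by $\operatorname{diag}(I_p,-I_n)$ turns $H$ into $-H$. Therefore
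\[
\frac{\partial\mathcal N}{\partial x_{i\mu}}=f'(H)_{i\mu}=2g(H)_{i\mu}.
\]
Fix a large integer $J$ and a smooth cutoff $\chi$ that equals $1$ near $0$ and is supported in $[-1,1]$. Let
\[
\widetilde g(x+\ii y)=\chi(y/\ell_1)\sum_{j\le J}g^{(j)}(x)\frac{(\ii y)^j}{j!}.
\]
This function is supported in $[E,E+\ell_1]\times[-\ell_1,\ell_1]$, and $|\bar\partial\widetilde g|\le C_J\ell_1^{-2}(|y|/\ell_1)^J$. We differentiate the Helffer--Sj\"ostrand formula $g(H)=\pi^{-1}\int\bar\partial\widetilde g(z)G(z)\,\dd^2z$. The result is
\begin{equation}\label{HS}
\partial^r\mathcal N=\int\bar\partial\widetilde g(z)\,P(G(z))\,\dd^2z=\int\bar\partial\widetilde g(z)\,\big[P(G(z))-P(R_*)\big]\,\dd^2z,
\end{equation}
where $P$ is a polynomial of degree $r$ in boundedly many matrix entries, with bounded coefficients. The second equality holds because $\int\bar\partial\widetilde g=0$.

The bound $\|G\|\le|y|^{-1}$ gives $|\partial^r\mathcal N|\le n^C$. It also shows that the region $|y|<k^{1/8}/n$ contributes at most $Cn^6k^{-(J-5)/8}$. This is less than $n^{-1}$ for large $J$, since $k\ge n^\vartheta$.

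The points with $y\ge k^{1/8}/n$ lie in $\mathcal D_{\vartheta/10}$ and satisfy $|z-E_-|\le C\delta k^{-1/2}$. We apply Proposition \ref{p:local}, Lemma \ref{l:stab}(iii) and (P). With high probability, every entry of $G(z)-R_*$ is $O(n^{-c})$, for all these $z$ and all $X'$. As $R_*$ is real, the same holds at $\bar z$. Since $\int|\bar\partial\widetilde g|\le C$, the lemma follows from \eqref{HS}.
\end{proof}

To prove \eqref{goal}, we replace the entries of $X^0$ by those of $X^1$ one at a time. At the step $(i,\mu)$, let $Z$ be the current matrix with its $(i,\mu)$ entry set to zero. We expand $\Theta$ around $Z$ to third order. The first two moments agree, and the fourth moments are $O(n^{-2})$. By Lemma \ref{l:der} and independence, the step changes $\E\Theta$ by
\begin{equation}\label{step}
\frac16\big(\E(x^1_{i\mu})^3-\E(x^0_{i\mu})^3\big)\,\E\,\partial_{i\mu}^3\Theta(Z)+O(n^{-2-c}).
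\end{equation}
If the original third moments vanish, the first term is $O(n^{-2-c})$ by Lemma \ref{l:trunc}.

Otherwise $Y=0$. Let $Z^-$ be $Z$ with its $i$-th row negated. This operation does not change singular values, so
\[
\partial_{i\mu}^3\Theta(Z^-)=-\partial_{i\mu}^3\Theta(Z).
\]
We pass from $Z$ to $Z^-$ by negating the $n-1$ random entries of that row one at a time. An entry and its negative have the same first two moments, and their third absolute moment is $O(n^{-3/2})$. A second order expansion of $\partial^3_{i\mu}\Theta$ and Lemma \ref{l:der} show that each negation changes $\E\,\partial_{i\mu}^3\Theta$ by $O(n^{-3/2-c})$. Hence
\[
2\,\big|\E\,\partial_{i\mu}^3\Theta(Z)\big|=\big|\E\,\partial_{i\mu}^3\Theta(Z)-\E\,\partial_{i\mu}^3\Theta(Z^-)\big|=O(n^{-1/2-c}).
\]
The third moments in \eqref{step} are $O(n^{-3/2})$, so the first term is again $O(n^{-2-c})$. Summing over the $pn$ steps proves \eqref{goal}. \qed

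\section{Proof of Theorem \ref{t:small}}\label{s:small}

We use the sampling lemma of \cite{TV} in the following form.

\begin{lemma}\label{l:sample}
Let $K$ be a positive definite $p\times p$ matrix. Let $\mathcal S$ be a uniformly random set of $s$ indices, and let $K_{\mathcal S}$ be the corresponding principal submatrix. Then
\[
\E\Big(\|K\|-\frac ps\|K_{\mathcal S}\|\Big)^2\le\frac ps\sum_{i=1}^pK_{ii}^2 .
\]
\end{lemma}

\begin{proof}
Let $\mathbf b_i$ be the columns of $K^{1/2}$. The matrix $\frac ps\sum_{i\in\mathcal S}\mathbf b_i\mathbf b_i^\top$ has mean $K$ and norm $\frac ps\|K_{\mathcal S}\|$. Its variance in Hilbert--Schmidt norm is at most the variance for sampling with replacement. That variance is at most $\frac ps\sum_i\|\mathbf b_i\|^4$.
\end{proof}

By Lemma \ref{l:trunc} we may assume that $X\in\mathcal C$. Then $X$ has full rank almost surely, and we put $K=(XX^\top)^{-1}$. Let $s=\lfloor n^{1/50}\rfloor$ and $\eta=n^{-1+1/500}\ge\delta$.

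\emph{Step 1: reduction to $s$ rows.} At $z=\ii\eta$, the number $\omega_2$ is purely imaginary. By Proposition \ref{p:local} and Lemma \ref{l:stab}(i), with high probability $\im g_1(\ii\eta)\ge c$, and $|G_{ii}(\ii\eta')|\le C$ for all $i$ and all $\eta\le\eta'\le T$.

If $\sigma(X)\ge L\eta$ for a constant $L\ge1$, then
\[
\im g_1(\ii\eta)=\frac1n\sum_{i=1}^p\frac{\eta}{\sigma_i^2+\eta^2}\le\frac2L\im g_1(\ii L\eta)\le\frac CL .
\]
This is impossible for large $L$, so $\sigma(X)\le C\eta$. Next, $K\preceq(1+\eta^2\|K\|)(XX^\top+\eta^2)^{-1}$ and $\|K\|=\sigma(X)^{-2}$. Therefore
\[
K_{ii}\le(1+\eta^2\|K\|)\,\eta^{-1}\im G_{ii}(\ii\eta)\le C\eta\|K\|.
\]
We apply Lemma \ref{l:sample} and Chebyshev's inequality. With probability $1-O(n^{-1/500})$, we have $\frac ps\|K_{\mathcal S}\|=\|K\|(1+O(n^{-7/1000}))$, and hence
\begin{equation}\label{sampled}
\sigma(X)=\sqrt{s/p}\;\|K_{\mathcal S}\|^{-1/2}+O(n^{-1-1/200}).
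\end{equation}

\emph{Step 2: the sampled rows are nearly Gaussian.} Condition on $\mathcal S$ and on the matrix $X'$ of the other rows. Let $O$ be an $n\times(s+k)$ matrix whose columns form an orthonormal basis of $\ker X'$, and let $\mathbf o_\mu^\top$ be its rows. By the Schur complement formula, $K_{\mathcal S}^{-1}=n^{-1}ZZ^\top$, where
\[
Z=\sum_{i\in\mathcal S}\sum_\mu\sqrt n\,x_{i\mu}\,\mathbf e_i\mathbf o_\mu^\top
\]
is an $s\times(s+k)$ matrix.

Apply Proposition \ref{p:local} to $X'$ at $\ii\eta'$, with $\eta'=2s/n$. Since $OO^\top\preceq\eta'^2(X'^\top X'+\eta'^2)^{-1}$, we get $\|\mathbf o_\mu\|^2\le Cs/n$ for all $\mu$, with high probability. As $\sum_\mu\|\mathbf o_\mu\|^2=s+k\le2s$, it follows that $\sum_\mu\|\mathbf o_\mu\|^3\le Cs^{3/2}n^{-1/2}$.

Let $\Gamma$ and $\Xi$ be independent standard Gaussian $s\times(s+k)$ matrices, independent of everything else. For any Borel set $B$, the function $V\mapsto\P(V+s^{-2}\Xi\in B)$ has third derivatives $O(s^6)$ in unit directions. Replace the variables $\sqrt n\,x_{i\mu}$ by standard Gaussians one at a time, which turns $Z$ into a copy of $\Gamma$. This shows that the total variation distance between $Z+s^{-2}\Xi$ and $\Gamma+s^{-2}\Xi$ is at most
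\[
Cs^6\cdot s\cdot s^{3/2}n^{-1/2}\le n^{-1/4}.
\]
Moreover, $\|\Xi\|\le C\sqrt s$ with high probability. Together with \eqref{sampled}, this yields a coupling in which
\[
\sigma(X)=\sqrt{s/(pn)}\;\sigma(\Gamma)+O(n^{-1-1/200})
\]
with probability $1-n^{-c}$. The same holds for $X^G$, and the theorem follows. \qed

\section{Proof of Theorem \ref{t:TW} and Corollary \ref{c:rank}}\label{s:gauss}

Assume that $k\to\infty$ and $k/n\to0$. Let $\Gamma$ be a standard Gaussian $p\times n$ matrix, and put
\[
\lambda_{\min}=\sigma(\Gamma)^2,\qquad\lambda_-=(\sqrt n-\sqrt p)^2,\qquad\nu=(k/2)^{2/3},\qquad m=n/\nu .
\]

\begin{proposition}\label{p:gauss}
For every $t\in\mathbb R$, we have $\P(\lambda_{\min}>\lambda_-+t\nu^2/n)\to F_1(-t)$.
\end{proposition}

We use the following characterization from \cite[Theorems 1.1 and 1.2]{RRV}, written for the linear equation rather than its Riccati transform. Let $a_t$ solve
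\begin{equation}\label{SDE}
\dd a_t=a_t'\,\dd x,\qquad\dd a_t'=(x-t)a_t\,\dd x+2a_t\,\dd B_x,\qquad a_t(0)=0,\quad a_t'(0)=1,
\end{equation}
where $B$ is a Brownian motion. Then $\P(a_t>0\text{ on }(0,\infty))=F_1(-t)$.

\subsection{Reduction to a recursion}

It suffices to treat the case $n\le2k^4$. Indeed, suppose that $n>2k^4$, and apply Lemma \ref{l:sample} to $K=(\Gamma\Gamma^\top)^{-1}$ with $s=k^4$. Here $K_{ii}^{-1}$ has law $\chi^2_{k+1}$, so $\|K\|/p-\|K_{\mathcal S}\|/s$ is $O(k^{-3})$ in probability. The matrix $K_{\mathcal S}^{-1}$ is Wishart with dimensions $(s,s+k)$. By the result for these dimensions, $\|K_{\mathcal S}\|/s$ is of order $k^{-2}$ and fluctuates on the larger scale $k^{-8/3}$. Finally, $p\lambda_-$ and its analogue for $(s,s+k)$ both equal $\frac{k^2}4(1+O(k^{-3}))$.

By \cite{Sil,DE}, the spectrum of $\Gamma\Gamma^\top$ has the same law as that of the symmetric tridiagonal matrix $\mathcal T$ with
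\[
\mathcal T_{jj}=q_j+e_{j-1},\qquad\mathcal T_{j,j+1}=\sqrt{q_je_j}.
\]
Here $q_j\sim\chi^2_{n-j+1}$ and $e_j\sim\chi^2_{p-j}$ are independent, and $e_0=0$. The Cholesky pivots of $\mathcal T-\lambda$ are $q_j-y_j$, where
\begin{equation}\label{ric}
y_1=\lambda,\qquad y_{j+1}=\Psi_j(y_j),\qquad\Psi_j(y)=\lambda+\frac{e_jy}{q_j-y}.
\end{equation}
So the leading $j\times j$ block of $\mathcal T-\lambda$ is positive definite exactly when $y_i<q_i$ for all $i\le j$. We write
\[
\lambda=\lambda_-+\Delta,\qquad\Delta=t\nu^2/n,\qquad y_*=n-\sqrt{np}=(1+o(1))\nu^{3/2}.
\]

\begin{lemma}\label{l:head}
Fix $J>0$, and let $\mathcal A_J$ be the event that the leading block of $\mathcal T-\lambda$ of size $\lceil Jm\rceil$ is positive definite. Then
\[
\liminf_n\P(\mathcal A_J)\ge F_1(-t),\qquad\lim_{J\to\infty}\limsup_n\P(\mathcal A_J)\le F_1(-t).
\]
\end{lemma}

\begin{proof}
Let $\rho=\sqrt{n/p}$. We linearize \eqref{ric} by writing $y_j=\beta_j/\alpha_j$, where $\alpha_1=1$, $\beta_1=\lambda$ and
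\[
\alpha_{j+1}=\rho(\alpha_j-\beta_j/q_j),\qquad\beta_{j+1}=\lambda\alpha_{j+1}+\rho\beta_je_j/q_j .
\]
Then $\mathcal A_J$ says that $\alpha_j>0$ for all $j\le\lceil Jm\rceil+1$. Put $\alpha_j'=(y_*\alpha_j-\beta_j)/\nu$ and $\xi_j=\rho(y_*-\lambda+e_j)/q_j-1$. The identities $\rho(1-y_*/n)=1$ and $\rho(y_*-\lambda_-)=y_*$ give
\begin{align*}
\alpha_{j+1}-\alpha_j&=\rho y_*\Big(\frac1n-\frac1{q_j}\Big)\alpha_j+\frac{\rho\nu}{q_j}\alpha_j',\\
\alpha_{j+1}'-\alpha_j'&=\xi_j\Big(\alpha_j'-\frac{y_*}\nu\alpha_j\Big)-\frac{\rho t}m\alpha_j .
\end{align*}

The following estimates are uniform for $j=O(m)$. In the first line, the two coefficients have means $o(1/m)$ and $(1+o(1))/m$, and variances $o(1/m)$. In the second line,
\[
\E\xi_j=\frac{1-(\rho-1)j-\rho\Delta}{n-j-1},\qquad\operatorname{Var}\xi_j=\frac{4+o(1)}n,\qquad\E(\xi_j-\E\xi_j)^4=O(n^{-2}).
\]
Since $\rho-1=(1+o(1))\nu^{3/2}/n$, we obtain
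\[
m\,\frac{y_*}\nu\,\E\xi_j=-\frac jm+o(1),\qquad m\Big(\frac{y_*}\nu\Big)^2\operatorname{Var}\xi_j=4+o(1).
\]
The term $\xi_j\alpha_j'$ is negligible because $y_*/\nu\to\infty$, and all coefficients have fourth moments $o(1/m)$. Also $\alpha_1'\to\infty$. Now apply the diffusion approximation theorem for Markov chains \cite[Chapter 7, Theorem 4.1]{EK}. The pair $(\alpha_j,\alpha_j')/\alpha_1'$, at $j=1+\lfloor mx\rfloor$, converges in law to $(a_t,a_t')$, uniformly on compact sets of $x$.

With probability tending to one, $q_j>y_*$ for all the indices involved. Then $\alpha_j,\alpha_j'>0$ implies $\alpha_{j+1}>0$. Since $a_t'(0)=1$, no sign change occurs near $x=0$. This gives $\liminf_n\P(\mathcal A_J)\ge\P(a_t>0\text{ on }(0,J])\ge F_1(-t)$.

In the other direction, $\limsup_n\P(\mathcal A_J)\le\P(a_t\ge0\text{ on }[0,J])$. The zeros of $a_t$ are simple because \eqref{SDE} is linear. Hence the right side tends to $F_1(-t)$ as $J\to\infty$.
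\end{proof}

\subsection{The lower tail}

\begin{lemma}\label{l:tail}
For all large constants $L$, we have $\limsup_n\P(\lambda_{\min}\le\lambda_--L\nu^2/n)\le Ce^{-cL}$.
\end{lemma}

\begin{proof}
Take $t=-L$, and put $n_j=n-j+1>k$. Clip $q_j$ and $e_j$ so that they lie within $n_j^{2/3}$ of their means. Since $n\le2k^4$, with probability $1-o(1)$ this changes none of them.

Let $y\in[y_*-\nu,y_*]$. The ratio $e_j/(q_j-y)$ is a $C/n_j$-Lipschitz function of the clipped variables, and these are subgaussian with variance proxy $Cn_j$. Hence $\Psi_j(y)-\E\Psi_j(y)$ is subgaussian with variance proxy $C\nu^3/n_j$. A second order expansion gives
\begin{align*}
\E\Psi_j(y)-y&=\lambda+\frac{(p-j)y}{n-j-y}-y+O\Big(\frac k{n_j}\Big)\\
&=-\frac{L\nu^2}n+\frac{(y-y_*)^2}{n-y}-\frac{jy(k-y)}{(n-j-y)(n-y)}+O\Big(\frac k{n_j}\Big)
\le-c\Big(L+\frac jm\Big)\frac{\nu^2}{n_j}.
\end{align*}
In the last step we used $k=o(\nu^2)$, and $j/m\ge\nu/2\ge L$ when $j\ge n/2$.

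Define $\bar y_1=y_*-\nu$ and $\bar y_{j+1}=\max\{y_*-\nu,\Psi_j(\bar y_j)\}$, and stop when this sequence exceeds $y_*$. The maps $\Psi_j$ are increasing on $[0,y_*]$. So if the sequence is never stopped, then $y_j\le\bar y_j\le y_*<q_j$ for all $j$, and $\lambda_{\min}>\lambda$.

Put $N_j=(\Psi_j(\bar y_j)-\E[\Psi_j(\bar y_j)\mid\bar y_j])/\nu$ before stopping, and $N_j=0$ afterwards. These are conditionally subgaussian martingale differences with variance proxies $v_j=C\nu/n_j$. Put $\mu_j=c(L+j/m)v_j$. If the sequence is stopped, then by looking at its last visit to $y_*-\nu$ we find $i\le j$ with
\begin{equation}\label{exc}
\sum_{l=i}^j(N_l-\mu_l)>1 .
\end{equation}

Split the indices into consecutive blocks, ending a block as soon as its sum of $\mu_l$ exceeds $1/4$. Suppose that $i$ lies in the block that starts at $i_0$. Then $\sum_{l=i_0}^{i-1}\mu_l\le1/4$, so \eqref{exc} implies
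\[
\Big|\sum_{l=i_0}^{i-1}N_l\Big|>\frac14\qquad\text{or}\qquad\sum_{l=i_0}^j(N_l-\mu_l)>\frac12 .
\]
For $l\ge i_0$ we have $\mu_l\ge c(L+i_0/m)v_l$. By the maximal inequality for exponential supermartingales, the probability that either event occurs for some such $i,j$ is at most $3e^{-c(L+i_0/m)}$.

For $0\le u\le\nu/2$, at most $C(L+u)$ blocks start in $[um,(u+1)m)$. The blocks that start after $n/2$ contribute at most $3ne^{-c\nu}=o(1)$. Summing over the blocks proves the lemma.
\end{proof}

\subsection{Conclusion of the proofs}

\begin{proof}[Proof of Proposition \ref{p:gauss}]
The upper bound follows from Lemma \ref{l:head}. For the lower bound, choose functions $\chi_1,\chi_2$ on the indices with $\chi_1^2+\chi_2^2=1$ and Lipschitz constants $C/(Jm)$. Let $\chi_1$ vanish for $j>2Jm$, and let $\chi_2$ vanish for $j\le Jm$. For any unit vector $\bv$ we have the localization identity
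\[
\bv^\top\mathcal T\bv=\sum_{l=1}^2(\chi_l\bv)^\top\mathcal T(\chi_l\bv)+\sum_j\mathcal T_{j,j+1}\,\bv(j)\bv(j+1)\sum_{l=1}^2\big(\chi_l(j+1)-\chi_l(j)\big)^2 .
\]
With probability $1-o(1)$, all the $\mathcal T_{j,j+1}$ are at most $2n$. The last term is then at most $CJ^{-2}\nu^2/n$ in absolute value.

The block of $\mathcal T$ on the indices $j>Jm$ dominates the tridiagonal model with dimensions $(p-\lfloor Jm\rfloor,n-\lfloor Jm\rfloor)$. The edge of that model is at least
\[
\lambda_-\big(1+\lfloor Jm\rfloor/n\big)=\lambda_-+(J+o(1))\nu^2/n .
\]
By Lemma \ref{l:tail}, this block exceeds $\lambda_-+J\nu^2/(3n)$ with probability at least $1-Ce^{-cJ}-o(1)$. Applying Lemma \ref{l:head} to the leading block, we get for large $J$
\[
\liminf_n\P(\lambda_{\min}>\lambda_-+t\nu^2/n)\ge F_1(-t-CJ^{-2})-Ce^{-cJ}.
\]
Now let $J\to\infty$ and use the continuity of $F_1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:TW}]
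We have $\nu^2/(n\lambda_-)=(1+o(1))/\nu$ and $2\nu=(2k^2)^{1/3}$. So Proposition \ref{p:gauss} is exactly \eqref{TW} for $X^G$. By passing to subsequences, we may assume that either $k\ge n^{1/1000}$ throughout or $k\le n^{1/1000}$ throughout. Apply Theorem \ref{t:large} in the first case and Theorem \ref{t:small} in the second. In both cases $\ell=o(k^{1/3}/n)$, and \eqref{compare} holds for $E=E_-+O(k^{1/3}/n)$. This transfers the limit to $X$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:rank}]
Let $r=\operatorname{rank}Y$. For $\zeta<0$ we have $(p-r)/n\le|\zeta|m_0(\zeta)\le p/n$. Hence, on bounded real intervals, $\phi$ differs by $O(r/n)$ from its value for $Y=0$. By \eqref{edge2}, $E_-=1-\sqrt{p/n}+o(k^{1/3}/n)$. By Theorem \ref{t:large}, it therefore suffices to treat $Y+X^G$.

\'Sniady's comparison theorem \cite{Sn}, in the real rectangular form of \cite[Section 1]{BGKS}, states that the singular values of $Y+X^G$ increase stochastically with those of $Y$. Thus $\sigma(Y+X^G)$ is stochastically at least $\sigma(X^G)$.

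For an upper bound, rotate so that only the first $r$ columns of $Y$ are nonzero. In the formula $\sigma(Y+X^G)=\min_{\|\bu\|=1}\|(Y+X^G)^\top\bu\|$, restrict $\bu$ to be orthogonal to the first $r$ columns of $Y+X^G$. This bounds $\sigma(Y+X^G)$ by the smallest singular value of a $(p-r)\times(n-r)$ Gaussian matrix with entries of variance $n^{-1}$. Finally,
\[
\sqrt{n-r}-\sqrt{p-r}=(\sqrt n-\sqrt p)\big(1+o(k^{-2/3})\big),
\]
so both bounds satisfy \eqref{TW} by Proposition \ref{p:gauss}.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{AEK} J. Alt, L. Erd\H{o}s and T. Kr\"uger. Local law for random Gram matrices. \emph{Electron. J. Probab.} 22, 2017.
\bibitem{BY} Z. D. Bai and Y. Q. Yin. Limit of the smallest eigenvalue of a large dimensional sample covariance matrix. \emph{Ann. Probab.} 21, 1993.
\bibitem{BGKS} J. Banks, J. Garza-Vargas, A. Kulkarni and N. Srivastava. Overlaps, eigenvalue gaps, and pseudospectrum under real Ginibre and absolutely continuous perturbations. arXiv:2005.08930.
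\bibitem{BLX} Z. Bao, J. Lee and X. Xu. Phase transition for the smallest eigenvalue of covariance matrices. \emph{Probab. Theory Related Fields}, 2025.
\bibitem{BF} A. Borodin and P. J. Forrester. Increasing subsequences and the hard-to-soft edge transition in matrix ensembles. \emph{J. Phys. A} 36, 2003.
\bibitem{CMS} C. Cacciapuoti, A. Maltsev and B. Schlein. Local Marchenko--Pastur law at the hard edge of sample covariance matrices. \emph{J. Math. Phys.} 54, 2013.
\bibitem{CL} Z. Che and P. Lopatto. Universality of the least singular value for sparse random matrices. \emph{Electron. J. Probab.} 24, 2019.
\bibitem{DMT} P. Deift, G. Menon and T. Trogdon. On the condition number of the critically-scaled Laguerre unitary ensemble. \emph{Discrete Contin. Dyn. Syst.} 36, 2016.
\bibitem{DY} X. Ding and F. Yang. Edge statistics of large dimensional deformed rectangular matrices. \emph{J. Multivariate Anal.} 192, 2022.
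\bibitem{DE} I. Dumitriu and A. Edelman. Matrix models for beta ensembles. \emph{J. Math. Phys.} 43, 2002.
\bibitem{Ed} A. Edelman. Eigenvalues and condition numbers of random matrices. \emph{SIAM J. Matrix Anal. Appl.} 9, 1988.
\bibitem{EYY} L. Erd\H{o}s, H.-T. Yau and J. Yin. Rigidity of eigenvalues of generalized Wigner matrices. \emph{Adv. Math.} 229, 2012.
\bibitem{EK} S. N. Ethier and T. G. Kurtz. \emph{Markov Processes: Characterization and Convergence}. Wiley, 1986.
\bibitem{FS} O. N. Feldheim and S. Sodin. A universality result for the smallest eigenvalues of certain sample covariance matrices. \emph{Geom. Funct. Anal.} 20, 2010.
\bibitem{HKR} Y. He, A. Knowles and R. Rosenthal. Isotropic self-consistent equations for mean-field random matrices. \emph{Probab. Theory Related Fields} 171, 2018.
\bibitem{KY} A. Knowles and J. Yin. Anisotropic local laws for random matrices. \emph{Probab. Theory Related Fields} 169, 2017.
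\bibitem{LVX} Y. Li, B. Valk\'o and J. Xu. Soft edge limit of the Laguerre beta-ensemble at the lower edge. Preprint (cited from memory; not used in the proofs).
\bibitem{PY} N. S. Pillai and J. Yin. Universality of covariance matrices. \emph{Ann. Appl. Probab.} 24, 2014.
\bibitem{RR} J. A. Ram\'irez and B. Rider. Diffusion at the random matrix hard edge. \emph{Comm. Math. Phys.} 288, 2009.
\bibitem{RRV} J. A. Ram\'irez, B. Rider and B. Vir\'ag. Beta ensembles, stochastic Airy spectrum, and a diffusion. \emph{J. Amer. Math. Soc.} 24, 2011.
\bibitem{RV} M. Rudelson and R. Vershynin. Smallest singular value of a random rectangular matrix. \emph{Comm. Pure Appl. Math.} 62, 2009.
\bibitem{SX} K. Schnelli and Y. Xu. Convergence rate to the Tracy--Widom laws for the largest eigenvalue of sample covariance matrices. \emph{Ann. Appl. Probab.} 33, 2023.
\bibitem{Sil} J. W. Silverstein. The smallest eigenvalue of a large dimensional Wishart matrix. \emph{Ann. Probab.} 13, 1985.
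\bibitem{Sn} P. \'Sniady. Random regularization of Brown spectral measure. \emph{J. Funct. Anal.} 193, 2002.
\bibitem{TV} T. Tao and V. Vu. Random matrices: the distribution of the smallest singular values. \emph{Geom. Funct. Anal.} 20, 2010; and Random matrices: universality of local eigenvalue statistics. \emph{Acta Math.} 206, 2011.
\bibitem{VLM} P. Vallet, P. Loubaton and X. Mestre. Improved subspace estimation for multivariate observations of high dimension: the deterministic signals case. \emph{IEEE Trans. Inform. Theory} 58, 2012.
\end{thebibliography}

\end{document}
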